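\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate,geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\partial}
\newcommand{\dL}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[The rate of coarsening in the nonlocal Allen--Cahn equation]{The rate of coarsening in the nonlocal Allen--Cahn equation with random initial data}
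\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nonlocal Allen--Cahn equation with random initial data coarsens with the predicted exponent $1/2$, in every dimension and at every volume fraction, when length is measured by the mean square curvature of the diffuse interface.
The main point is the lower bound on this length, which holds up to logarithms and is false without randomness.
We deduce that the energy density tends to zero and, for data with cubic symmetry in dimension $d\ge2$, that each phase contains balls of algebraically growing radius.
The same is true for the unconstrained equation with symmetric data.
The proof rests on an entropy built from a positive solution of the linearized equation.
Curvature forces this entropy to grow, while a Wegner-type estimate, uniform in the Lagrange multiplier, limits its size.
\end{abstract}

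\maketitle

\section{Introduction}

This paper is about the long-time dynamics of Golovaty's nonlocal Allen--Cahn equation~\cite{Golovaty}
\begin{equation}\label{eq:AC}
\p_tu=\Delta u-W'(u)+\lambda\sqrt{2W(u)},\qquad W(u)=\tfrac12(1-u^2)^2,
\end{equation}
on a large torus $\T=\R^d/L\Z^d$. With $\av{\cdot}$ denoting the spatial average,
\begin{equation}\label{eq:lambda}
\lambda(t)=-\frac{\av{(\Delta u-W'(u))\sqrt{2W(u)}}}{\av{2W(u)}}
\end{equation}
is the Lagrange multiplier that keeps the mass $\av{\phi(u)}$ constant, where $\phi(u)=u-u^3/3$. The energy per unit volume
\[
E(t)\coloneqq\av{\tfrac12|\nabla u|^2+W(u)}
\]
satisfies $E'=-\av{(\p_tu)^2}$. Our unit of length is the width of the interface. On the unit torus this width becomes $\varepsilon=1/L$.

Mass-conserving Allen--Cahn equations originate in the work of Rubinstein and Sternberg~\cite{RS} on phase separation. On large scales they behave like volume-preserving mean curvature flow, whose normal velocity is $\lambda-H$. For \eqref{eq:AC} and close variants, weak solutions of this flow arise in the sharp-interface limit \cite{Takasao,LauxSimon,Poiatti}, and Kroemer and Laux~\cite{KL} obtained the rate $O(\varepsilon)$ while the limit is smooth. These results follow a given macroscopic interface for a bounded time. The final state of a phase of finite volume is studied in \cite{JMOS,BMR}.

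The model is meant to describe a different regime, the one after a quench. A nearly homogeneous mixture breaks up into a very large number of small domains, whose size then grows. Wagner~\cite{Wagner} predicted the growth law $t^{1/2}$ for dilute droplets, and Allen and Cahn~\cite{AllenCahn} predicted it for the unconstrained equation. The same exponent is expected at all volume fractions \cite{Bray,SireMajumdar}.

Rigorous work on coarsening has mostly produced \emph{upper} bounds on the growth. Kohn and Otto~\cite{KO} proved them for Cahn--Hilliard equations, Dai and Pego~\cite{DaiPego} for mean-field models, and Mugnai and Seis~\cite{MugnaiSeis} for volume-preserving mean curvature flow under an assumption on collisions. A matching \emph{lower} bound cannot hold for all initial data. Every constant is an equilibrium of \eqref{eq:AC}--\eqref{eq:lambda}, and in the sharp-interface limit so is every array of equal balls and every periodic surface of constant mean curvature. The dissipation measures only $\lambda-H$ and does not see these patterns. One has to show that typical solutions do not linger near them, at any scale. Lower bounds are known for mean-field models~\cite{Conlon}, and the slow coarsening of widely separated kinks on the line is well understood \cite{CarrPego,ER}. Hairer, L\^e and Rosati~\cite{HLR} described how interfaces form from small random data and then start to move by mean curvature. To our knowledge, no lower bound on the coarsening rate is known for a phase-field equation in dimension $d\ge2$.

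We prove such a bound, with the predicted exponent. To define the length scale, write
\[
u=\tanh z,\qquad G\coloneqq1-u^2=\sqrt{2W(u)},\qquad\sigma\coloneqq1-|\nabla z|^2,
\]
and set
\begin{equation}\label{eq:ell}
\frac1{\ell(t)^2}\coloneqq\frac{\av{G^2(|\nabla^2z|^2+\sigma^2)}}{\av{G^2}}.
\end{equation}
If $z$ is the signed distance to a hypersurface of large reach, then to leading order $\ell^{-2}$ is the mean of $|A|^2$, where $A$ is the second fundamental form. In general, $\ell$ bounds from below the radii of curvature of the level sets, the diameter of a typical droplet, and Wagner's critical radius $(d-1)/|\lambda|$; see Lemma~\ref{lem:ell}.

The idea is easiest to explain, formally, for a sharp interface $\Sigma$. Push $\Sigma$ to one side and keep $\lambda(t)$ fixed. The normal displacement $J>0$ solves $\p_tJ=\Delta_\Sigma J+|A|^2J$, so on average $\log J$ grows at least at the rate $|A|^2$. But the mean of $J$ is the derivative of a volume fraction with respect to the noise, and this is at most polynomial in $t$. Hence the time integral of the mean of $|A|^2$ should be at most a power of $\log t$.

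Several ingredients are borrowed. Taking the logarithm of a positive Jacobi field is the classical route to stability~\cite{FCS}, and our entropy inequality is a time-dependent relative of the inequality of Sternberg and Zumbrun~\cite{SZ}. One-sided perturbations are the usual source of genericity for order-preserving flows \cite{Hirsch,EvansSpruck,CCMS}. The bound on the mean of $J$ imitates Wegner's estimate for random Schr\"odinger operators~\cite{Wegner}. The variable $z$ and the inequality $\sigma\ge0$ go back to Modica~\cite{Modica} and Ilmanen~\cite{Ilmanen}, and for \eqref{eq:AC} to Takasao~\cite{Takasao}.

\subsection{Notation}
Functions on $\T$ are identified with periodic functions on $\R^d$. The \emph{volume fraction} of a set $\Omega\subset\T$ is $\av{\one_\Omega}$. Probability and expectation are denoted by $\PP$ and $\EE$. The constants $c,C,T_0$ are positive and may change from line to line. They depend only on $d$ and on the objects fixed in Definition~\ref{def:data}, and never on $L$ or $T$.

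\section{Main results}

Our first theorem bounds $\ell$ from both sides, up to a time which is a power of the size of the system.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $u$ solve \eqref{eq:AC}--\eqref{eq:lambda} with random initial data as in Definition~\ref{def:data} below. With probability at least $1-\exp(-L^{1/3})$, the following hold for all integers $T$ with $T_0\le T\le L^{1/10}$.
\begin{enumerate}[(i)]
\item \emph{Lower bound on the coarsening rate.} For every $R\ge T^{1/3}$,
\[
\big|\{t\in[0,T]:\ell(t)\le R\}\big|\le CR^2\log^3T.
\]
\item \emph{Upper bound on the coarsening rate.} $\displaystyle\int_0^T\frac{\dL t}{\ell(t)^2}\ge c\log\log T$.
\item \emph{Decay of the energy.} $\dfrac cT\le E(T)\le\dfrac C{\log T}$.
\end{enumerate}
\end{theorem}

In particular,
\begin{equation}\label{eq:most}
\ell(t)>\frac{T^{1/2}}{\log^2T}\quad\text{for all $t\in[0,T]$ outside a set of measure $\frac{CT}{\log T}$.}
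\end{equation}
Conversely, (ii) excludes any bound $\ell(t)\ge c(1+t)^\alpha$ with $\alpha>1/2$ and $c$ independent of $T$. So $1/2$ is the only possible growth exponent. All large times are covered as $L\to\infty$.

The unconstrained equation admits a slightly sharper estimate.

\begin{theorem}\label{thm:AC}
Let $u$ solve \eqref{eq:AC} with $\lambda\equiv0$. In Definition~\ref{def:data} let $b=0$ and let the law of $\omega_k$ be even. Then the conclusions of Theorem~\ref{thm:main} hold, and moreover
\[
\int_0^T\frac{\dL t}{\ell(t)^2}\le C\log^2T.
\]
\end{theorem}

An interface of small curvature could still consist of many thin parallel layers. If the data single out no coordinate direction, such layers cannot fill space. Put $\gamma(r)\coloneqq r$ if $d=2$ and $\gamma(r)\coloneqq\log(2r)$ if $d\ge3$.

\begin{theorem}\label{thm:domains}
In the setting of Theorem~\ref{thm:main} or~\ref{thm:AC}, let $d\ge2$, let $b$ be constant and let $\rho$ be invariant under the symmetries of the cube. Then, with the same probability and for the same $T$, the following holds. If $t\in[0,T]$, $r\in[1,T]$ and $r^d\gamma(r)\le c\,\ell(t)^2$, then each of the two sets
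\[
\{x\in\T:\pm u(t,\cdot)\ge\tfrac12\text{ on }B_r(x)\}
\]
has volume fraction at least $c$.
\end{theorem}

At the times in \eqref{eq:most} one may thus take $r=T^\beta$ for any $\beta<1/\max\{d,3\}$, once $T$ is large.

These theorems do not give the whole physical picture. For $d\ge2$ one expects $E\sim t^{-1/2}$, and one expects the exponent $1/2$ in Theorem~\ref{thm:domains} as well. We prove neither statement. For $d=1$ the logarithm in Theorem~\ref{thm:main}(iii) is the expected rate~\cite{CarrPego}. We have not tried to optimize the restriction $T\le L^{1/10}$.

\begin{definition}\label{def:data}
Fix a lattice $p\Z^d$, a smooth $p\Z^d$-periodic function $b$, a function $0\le\rho\in C_c^\infty(\R^d)$ with $\sum_{k\in p\Z^d}\rho(\cdot-k)=1$, and a probability law with bounded density on a compact interval $I$. Let $L\in p\mathbb N$. To the \emph{sites} $k\in p\Z^d/L\Z^d$ attach independent variables $\omega_k$ with this law. The \emph{random initial data} are $u(0,\cdot)=\tanh z_0$, where
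\[
z_0\coloneqq b+\sum_{k\in p\Z^d}\omega_k\,\rho(\cdot-k).
\]
We require that $|\nabla z_0|\le1$ for all choices of $\omega_k\in I$.
\end{definition}

The last requirement holds if $|\nabla b|<1$ and $I$ is short. Arbitrarily small perturbations of any homogeneous state $u\in(-1,1)$ are therefore included.

In the variable $z$, equations \eqref{eq:AC} and \eqref{eq:lambda} read
\begin{equation}\label{eq:z}
V\coloneqq\p_tz=\Delta z+2u\sigma+\lambda,\qquad\lambda=-\frac{2\av{G^2u(1+|\nabla z|^2)}}{\av{G^2}}.
\end{equation}
Here we used $\nabla G=-2uG\nabla z$. Linearizing the first equation with $\lambda$ held fixed gives
\begin{equation}\label{eq:J}
\p_tJ=\cL J+2G\sigma J,\qquad\cL J\coloneqq\Delta J-4u\nabla z\cdot\nabla J=G^{-2}\dv(G^2\nabla J).
\end{equation}
Each derivative $\p_iz$ solves \eqref{eq:J}, and so
\begin{equation}\label{eq:sigma}
\p_t\sigma=\cL\sigma+2|\nabla^2z|^2-4G\sigma|\nabla z|^2.
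\end{equation}
By the maximum principle, $0\le\sigma\le1$ at all times. Hence $|\lambda|\le4$ and the solution is global and smooth. The energy density is
\[
e=aG^2,\qquad a\coloneqq\tfrac12(1+|\nabla z|^2)\in[\tfrac12,1],
\]
so that $\frac12\av{G^2}\le E\le\av{G^2}\le1$. Both for the multiplier \eqref{eq:lambda} and for $\lambda\equiv0$ we have $\lambda\av{G^2V}=0$. Therefore $E'=-\av{G^2V^2}$ and
\begin{equation}\label{eq:Hell}
-E'+\lambda^2\av{G^2}=\av{G^2(\Delta z+2u\sigma)^2}\le(d+4)\,\ell^{-2}\av{G^2}.
\end{equation}

The next lemma records what a large value of $\ell$ means. It is proved at the end of the paper.

\begin{lemma}\label{lem:ell}
At any time with $\ell\ge2$ we have $|\lambda|\le C/\ell$ and $E\le C/\log\ell$. Let in addition $d\ge2$, and normalize $|\nabla\phi(u)|\dL x$, which is an average of the surface measures of the level sets of $u$, to a probability measure. Then the second fundamental form of the level sets has mean norm at most $2/\ell$. Their components of diameter at most $r<L/2$ have total measure at most $2r/\ell$.
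\end{lemma}

From now on, $J$ is the solution of \eqref{eq:J} with $J(0,\cdot)=1$. Since $\sigma\ge0$, we have $J\ge1$. Theorems~\ref{thm:main} and~\ref{thm:AC} follow from two propositions. The first is deterministic and says that a solution has to coarsen unless $J$ becomes very large. The second says that for random data $J$ does not.

\begin{proposition}\label{prop:entropy}
Let $z$ be a smooth solution with $|\nabla z|\le1$, where $\lambda$ is given by \eqref{eq:lambda} or vanishes. Let $\Lambda\ge1$ and $\kappa\in[e^{-\Lambda},1]$, and assume
\[
\av{G^3}\ge\kappa\ \text{ on }[0,T],\qquad\int_0^T\av{G^3\one_{\{J>e^\Lambda\}}}\dL t\le\kappa\Lambda.
\]
Then, with $C=C(d)$ and for all $R>0$,
\[
\big|\{t\in[0,T]:\ell(t)\le R\}\big|\le C\Lambda^3\big(R^2+\kappa^{-2/3}\big).
\]
If $\lambda\equiv0$, then $\int_0^T\ell^{-2}\dL t\le C\Lambda^2$.
\end{proposition}

\begin{proposition}\label{prop:noise}
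In the setting of Theorem~\ref{thm:main} or~\ref{thm:AC}, with probability at least $1-\exp(-L^{1/3})$ and for all integers $T\in[T_0,L^{1/10}]$,
\[
\av{G^3}\ge\frac cT\ \text{ on }[0,T],\qquad\int_0^T\av{G^3\one_{\{J>T^{d+2}\}}}\dL t\le\frac CT.
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:AC}]
By Proposition~\ref{prop:noise}, for large $T$ we may apply Proposition~\ref{prop:entropy} with $\Lambda=(d+2)\log T$ and $\kappa=c/T$. This gives (i) and the additional estimate in Theorem~\ref{thm:AC}. By (i) there is a time $t\le T$ with $\ell(t)>T^{1/3}$. Lemma~\ref{lem:ell} then yields $E(T)\le E(t)\le C/\log T$. Since $E\ge\frac12\av{G^3}$, we obtain (iii). Finally, \eqref{eq:Hell} implies
\[
C\int_0^T\ell^{-2}\dL t\ge\log\frac{E(0)}{E(T)},
\]
and $E(0)\ge c$ because $z_0$ is bounded. So (ii) follows from (iii).
\end{proof}

\section{Entropy estimate: Proof of Proposition~\ref{prop:entropy}}

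In this section all constants depend only on $d$. We use the two rates
\[
K\coloneqq\frac{\av{G^2|\nabla^2z|^2+G^3\sigma}}{E},\qquad D\coloneqq\frac{\av{G^2V^2}}{E}=-(\log E)'.
\]
The entropy will control $K$, and the energy controls $D$. We first show that together they control $\lambda$ and $\ell^{-1}$, provided $\lambda$ is not too large.

\begin{lemma}\label{lem:static}
At every time,
\begin{align}
\lambda^2\av{G^3}&\le C(K+D)E,\label{eq:static1}\\
\lambda^2+\ell^{-2}&\le C(K+D)&&\text{if }|\lambda|\le1,\label{eq:static2}\\
|\lambda'|&\le C\sqrt{D(K+D)}&&\text{if }\tfrac12\le|\lambda|\le1.\label{eq:static3}
\end{align}
\end{lemma}

\begin{proof}
Let $f\coloneqq2u\sigma+\lambda=V-\Delta z$. Then $\av{G^2f^2}\le C(K+D)E$, and \eqref{eq:static1} follows from $\lambda^2\le2f^2+8\sigma$.

Now let $|\lambda|\le1$. At a point where $\sigma\ge\frac34$, either $|u|\ge\frac9{10}$ and $|f|\ge\frac13$, or $|u|<\frac9{10}$ and $G\sigma\ge\frac18$. Hence $\av{G^2\one_{\{\sigma\ge3/4\}}}\le C(K+D)E$. At all other points $4|\nabla z|^2\ge1$. Averaging the identity
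\begin{equation}\label{eq:div}
\dv(G^2u\nabla z)=G^2u\Delta z+(5G^3-4G^2)|\nabla z|^2
\end{equation}
gives $4\av{G^2|\nabla z|^2}\le5\av{G^3}+C\sqrt K\,E$. Altogether,
\[
E\le\av{G^2}\le5\av{G^3}+C\big(\sqrt K+K+D\big)E.
\]
If $K+D$ is small, this gives $\av{G^3}\ge E/10$, and \eqref{eq:static1} implies $\lambda^2\le C(K+D)$. Otherwise that bound is trivial. Since $u^2+G=1$,
\[
\av{G^2\sigma^2}=\tfrac14\av{G^2(f-\lambda)^2}+\av{G^3\sigma^2}\le C(K+D)E,
\]
which completes the proof of \eqref{eq:static2}.

Finally, differentiate the formula for $\lambda$ in \eqref{eq:z}. We have $\p_tG^2=-4uG^2V$, and the only term containing $\nabla V$ is a multiple of $\av{G^2u\nabla z\cdot\nabla V}$. Integrating it by parts with \eqref{eq:div}, we find
\[
|\lambda'|\le\frac CE\av{G^2|V|(1+|\nabla^2z|)}\le C\sqrt{D(1+K)}.
\]
If $\frac12\le|\lambda|\le1$, then $K+D\ge c$ by \eqref{eq:static2}, and \eqref{eq:static3} follows.
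\end{proof}

Choose a smooth, concave, nondecreasing function $F\le\Lambda+1$ with $F(h)=h$ for $h\le\Lambda$. Define
\[
\eta\coloneqq F(\log J),\qquad S\coloneqq\frac{\av{e\eta}+\frac12\av{G^2}}{E},\qquad\cR\coloneqq\frac{\av{G^3\one_{\{J>e^\Lambda\}}}}{E}.
\]
The quantity $S$ is our entropy. Because $J\ge1$, we have $0\le\eta\le\Lambda+1$ and $0\le S\le\Lambda+2$.

\begin{lemma}\label{lem:entropy}
The entropy satisfies
\begin{equation}\label{eq:S}
S'\ge\tfrac18K-C\Lambda\big(D+|\lambda|\sqrt D\big)-2\cR.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:J}, the function $h=\log J$ solves $\p_th=\cL h+|\nabla h|^2+2G\sigma$. Since $F''\le0$ and $0\le F'\le1$,
\[
\p_t\eta\ge\cL\eta+|\nabla\eta|^2+2G\sigma\one_{\{J\le e^\Lambda\}}.
\]
The energy density satisfies
\[
\p_te=\dv(G^2V\nabla z)-G^2V(V-\lambda).
\]
Recall that $e=aG^2$, and note that $\nabla a=\nabla^2z\,\nabla z$. Integration by parts gives
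\begin{align*}
\ddt\av{e\eta}\ge{}&\big\langle G^2\big(a|\nabla\eta|^2-(\nabla^2z\,\nabla z+V\nabla z)\cdot\nabla\eta\big)\big\rangle\\
&+2\av{aG^3\sigma}-2\cR E-\av{\eta G^2V(V-\lambda)}.
\end{align*}
We complete the square in $\nabla\eta$ and use $|\nabla z|^2\le a$. This leads to
\begin{equation}\label{eq:eeta}
\begin{split}
\ddt\av{e\eta}\ge{}&-\tfrac14\av{G^2(|\nabla^2z|+|V|)^2}+2\av{aG^3\sigma}\\
&-2\cR E-C\Lambda\big(D+|\lambda|\sqrt D\big)E.
\end{split}
\end{equation}

The Hessian term has the wrong sign, and the second summand of $S$ is there to compensate for it. On the one hand, \eqref{eq:sigma} gives
\[
\av{G^2\p_t|\nabla z|^2}=-2\av{G^2|\nabla^2z|^2}+4\av{G^3\sigma|\nabla z|^2}.
\]
On the other hand, \eqref{eq:z} gives $\Delta z-4u|\nabla z|^2=-\Delta z-4u+2V-2\lambda$. Using $\lambda\av{G^2V}=0$ and $\p_tG^2=-4uG^2V$, we get
\begin{align*}
\av{G^2\p_t|\nabla z|^2}&=2\av{G^2\nabla z\cdot\nabla V}=-2\av{G^2V(\Delta z-4u|\nabla z|^2)}\\
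&=2\av{G^2V\Delta z}-2\ddt\av{G^2}-4\av{G^2V^2}.
\end{align*}
Comparing the two expressions,
\begin{equation}\label{eq:G2}
\ddt\av{G^2}=\av{G^2|\nabla^2z|^2}-2\av{G^3\sigma|\nabla z|^2}+\av{G^2V\Delta z}-2\av{G^2V^2}.
\end{equation}

Add one half of \eqref{eq:G2} to \eqref{eq:eeta}. The terms with $G^3\sigma$ combine to $\av{G^3\sigma}$, since $2a-|\nabla z|^2=1$. The term $\av{G^2|\nabla^2z|^2}$ now has the coefficient $\frac14$, and half of it absorbs the products of $V$ with $\nabla^2z$. Thus $(SE)'/E$ is bounded below by the right-hand side of \eqref{eq:S}. Since $S'=(SE)'/E+SD\ge(SE)'/E$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
The assumptions give $\kappa/2\le E\le1$, and therefore
\[
\int_0^TD\dL t\le2\Lambda,\qquad\int_0^T\cR\dL t\le2\Lambda.
\]
If $\lambda\equiv0$, integrating \eqref{eq:S} gives $\int_0^TK\dL t\le C\Lambda^2$, and \eqref{eq:static2} finishes the proof.

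In the constrained case let $\chi=\chi(\lambda(t))\in[0,1]$ be a smooth cutoff which equals $1$ for $|\lambda|\le\frac12$ and $0$ for $|\lambda|\ge1$. By \eqref{eq:S}, \eqref{eq:static2}, \eqref{eq:static3} and Young's inequality,
\begin{align*}
(\chi^2S)'&\ge\tfrac18\chi^2K-C\Lambda D-C\Lambda\chi\sqrt{D(K+D)}-2\cR\\
&\ge\tfrac1{16}\chi^2K-C\Lambda^2D-2\cR.
\end{align*}
Let $B\coloneqq\{t\in[0,T]:|\lambda(t)|>\frac12\}$. Integrating and using \eqref{eq:static2} again, we obtain
\begin{equation}\label{eq:good}
\int_{[0,T]\setminus B}\big(K+\lambda^2+\ell^{-2}\big)\dL t\le C\Lambda^3.
\end{equation}

It remains to bound $|B|$. By \eqref{eq:good} and $|\lambda|\le4$,
\[
\int_0^T|\lambda|\sqrt D\dL t\le C\Lambda^2+C(\Lambda|B|)^{1/2}.
\]
Hence \eqref{eq:S} gives $\int_0^T(K+D)\dL t\le C\Lambda^3+C\Lambda^{3/2}|B|^{1/2}$. On $B$, the estimate \eqref{eq:static1} and $E\le\av{G^2}\le\av{G^3}^{2/3}$ imply $K+D\ge c\kappa^{1/3}$. Consequently
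\[
\kappa^{1/3}|B|\le C\Lambda^3+C\Lambda^{3/2}|B|^{1/2},
\]
that is, $|B|\le C\Lambda^3\kappa^{-2/3}$. Chebyshev's inequality applied to \eqref{eq:good} now proves the claim.
\end{proof}

\section{Averaging over the noise: Proof of Proposition~\ref{prop:noise}}\label{sec:noise}

The multiplier depends on all the variables $\omega_k$, so the solution is neither a monotone nor a local function of them. We will prove the required estimates for every forcing in a large deterministic family at once, and show that the true multiplier is always very close to a member of this family.

Fix an integer $T\in[T_0,L^{1/10}]$. For a bounded measurable function $\mu$ on $[0,T]$, let $z^\mu$ solve
\[
\p_tz=\Delta z+2\tanh z\,(1-|\nabla z|^2)+\mu(t),\qquad z(0,\cdot)=z_0,
\]
and let $u^\mu,G^\mu,J^\mu$ be the associated quantities. Equations \eqref{eq:J} and \eqref{eq:sigma} remain valid, so $|\nabla z^\mu|\le1$. The derivative $J_k^\mu\coloneqq\p z^\mu/\p\omega_k$ solves \eqref{eq:J} with the periodization of $\rho(\cdot-k)$ as initial datum. In particular,
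\begin{equation}\label{eq:Jk}
J^\mu_k\ge0,\qquad\sum_kJ^\mu_k=J^\mu.
\end{equation}
The true solution is $z=z^\lambda$. By Duhamel's formula, $|\nabla z|\le1$ and $|\lambda|\le4$, it satisfies
\begin{equation}\label{eq:unit}
|z(t,x)-z(s,x)|\le C\qquad\text{for }|t-s|\le1.
\end{equation}

\begin{lemma}\label{lem:speed}
For $t\le T$ we have $J_k^\mu(t,x)\le e^{CT-\dist(x,k)}$. If $z,\tilde z$ are the solutions belonging to $(\mu,\omega)$ and $(\tilde\mu,\tilde\omega)$, and $N\coloneqq\{k:\omega_k\ne\tilde\omega_k\}$, then
\[
\big(|z-\tilde z|+|GJ-\tilde G\tilde J|\big)(t,x)\le e^{CT}\big(\|\mu-\tilde\mu\|_{L^1(0,T)}+e^{-\dist(x,N)}\big).
\]
\end{lemma}

\begin{proof}
For a $1$-Lipschitz function $\varphi$ put $\|v\|_\varphi\coloneqq\sup e^\varphi(|v|+|\nabla v|)$. Suppose that $\p_tv=\Delta v+\beta\cdot\nabla v+\alpha v+f$ with $|\alpha|,|\beta|\le4$. For $t\le1$, the integrals of the heat kernel and of its gradient against $e^{|x|}$ are bounded by $C$ and $Ct^{-1/2}$. Duhamel's formula and Gronwall's lemma, iterated over unit time intervals, therefore give
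\begin{equation}\label{eq:linear}
\sup_{t\le T}\|v(t)\|_\varphi\le e^{CT}\Big(\|v(0)\|_\varphi+\sup_{[0,T]\times\T}e^\varphi|f|\Big).
\end{equation}
With $\varphi=\dist(\cdot,k)$ this bounds $J_k^\mu$. With $\varphi=0$ it gives $|J|+|\nabla J|\le e^{CT}$.

For the second claim we change $\omega$ and $\mu$ one at a time. The difference $w=z-\tilde z$ solves an equation of the above form with $f=\mu-\tilde\mu$. If $\mu=\tilde\mu$, apply \eqref{eq:linear} with $\varphi=\dist(\cdot,N)$, for which $\|w(0)\|_\varphi\le C$. If $\omega=\tilde\omega$, apply it with $\varphi=0$ to $w-\int_0^t(\mu-\tilde\mu)$. In both cases $|w|+|\nabla w|$ obeys the asserted bound. Finally, $J-\tilde J$ solves an equation of the same form with zero initial datum and $|f|\le e^{CT}(|w|+|\nabla w|)$, so \eqref{eq:linear} applies once more.
\end{proof}

Because of the factor $e^{CT}$ we need to approximate $\lambda$ with exponential accuracy. Analyticity in time makes this affordable.

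\begin{lemma}\label{lem:net}
There is a deterministic set $\cN$ of at most $\exp(CT^3)$ bounded functions on $[0,T]$ with the following property. For every $\omega$ there is $\mu\in\cN$ such that
\begin{equation}\label{eq:shadow}
|z-z^\mu|+|GJ-G^\mu J^\mu|\le e^{-T}\quad\text{on }[0,T]\times\T.
\end{equation}
\end{lemma}

\begin{proof}
If $\lambda\equiv0$, take $\cN=\{0\}$. Otherwise we first show that, for every $t>0$, the function $\lambda$ extends holomorphically to the disc of radius $c\min\{t,1\}$ about $t$, with $|\lambda|\le C$ there.

Fix $t_0\ge0$ and put $\bar z=z(t_0,\cdot)$. If $Z$ is complex-valued and $\|Z-\bar z\|_\infty\le c_0$, then $\cosh Z/\cosh\bar z=1+O(c_0)$. For a small absolute constant $c_0$ this gives $|\tanh Z|\le2$ and $|\av{\cosh^{-4}Z}|\ge\frac12\av{|\cosh Z|^{-4}}$. Hence both terms of
\[
\mathcal F(Z)\coloneqq2\tanh Z\,(1-\nabla Z\cdot\nabla Z)-\frac{2\av{\cosh^{-4}Z\,\tanh Z\,(1+\nabla Z\cdot\nabla Z)}}{\av{\cosh^{-4}Z}}
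\]
are holomorphic, bounded and Lipschitz maps from
\[
\mathcal U\coloneqq\{Z\in C^1(\T;\mathbb C):\|Z-\bar z\|_\infty\le c_0,\ \|\nabla Z\|_\infty\le C_0\}
\]
to $C^0$, with bounds that depend only on $d$ and $C_0$. For $|\arg\tau|<\pi/4$ the heat kernel gives
\begin{gather*}
\|e^{\tau\Delta}\bar z-\bar z\|_\infty\le C|\tau|^{1/2},\qquad\|\nabla e^{\tau\Delta}\bar z\|_\infty\le C,\\
\|e^{\tau\Delta}f\|_\infty+|\tau|^{1/2}\|\nabla e^{\tau\Delta}f\|_\infty\le C\|f\|_\infty.
\end{gather*}
Choose $C_0=C_0(d)$ large and then $c=c(d)$ small. The map
\[
Z\mapsto e^{\tau\Delta}\bar z+\int_0^\tau e^{(\tau-s)\Delta}\mathcal F(Z(s))\dL s
\]
is then a contraction on the holomorphic maps from $\{0<|\tau|<c,\ |\arg\tau|<\pi/4\}$ to $\mathcal U$. For real $\tau$ its fixed point equals $z(t_0+\tau,\cdot)$, and the second term of $\mathcal F$ extends $\lambda$. As $t_0$ is arbitrary, the claim follows.

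Let $\tau_0=e^{-C_1T}$ with a large constant $C_1$. Split $[\tau_0,T]$ into at most $CT$ intervals, each contained in one of the above discs shrunk by the factor $\frac12$. On each interval the Taylor polynomial of $\lambda$ of degree $n=\lceil2C_1T\rceil$ has error at most $C\tau_0$. After scaling the disc to radius one, its coefficients are bounded by $C$. We round them to multiples of $\tau_0$, which leaves at most $\exp(CT^2)$ possibilities per interval. Let $\cN$ consist of all the resulting piecewise polynomials, extended by zero to $[0,\tau_0)$. Then $\|\lambda-\mu\|_{L^1}\le CT\tau_0$ for some $\mu\in\cN$, and Lemma~\ref{lem:speed} gives \eqref{eq:shadow} if $C_1$ is large enough.
\end{proof}

We will use McDiarmid's inequality~\cite{McDiarmid}: if $Y$ is a function of $n$ independent variables, and changing one of them changes $Y$ by at most $\delta$, then
\[
\PP(|Y-\EE Y|>s)\le2\exp\big(-2s^2/(n\delta^2)\big).
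\]
Call $Y=Y(\omega)$ \emph{admissible} if this applies with $\delta=CT^{d+1}L^{-d}$. Since $T\le L^{1/10}$, an admissible variable satisfies
\begin{equation}\label{eq:conc}
|Y-\EE Y|\le\frac1T
\end{equation}
except with probability $2\exp(-cL^dT^{-2d-4})\le2\exp(-cL^{2/5})$. For each $T$, the rest of the paper uses a deterministic list of at most $\exp(CT^3)$ admissible variables, and $T^4\le L^{2/5}$. So, if $T_0$ is large, \eqref{eq:conc} holds for all of them and for all integers $T\in[T_0,L^{1/10}]$ with probability at least $1-\exp(-L^{1/3})$. We work on this event from now on.

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
\emph{Step 1: The bound on $J$.} Fix $\mu\in\cN$ and $(t,x)\in[0,T]\times\T$. The function $\omega_k\mapsto u^\mu(t,x)$ takes values in $(-1,1)$ and has the nonnegative derivative $G^\mu J^\mu_k$. Integrating first over $\omega_k$, whose density is bounded, we find $\EE[G^\mu J_k^\mu]\le C$. We use this for the $CT^d$ sites within distance $CT$ of $x$. By Lemma~\ref{lem:speed} the other sites contribute at most $1$ to the sum in \eqref{eq:Jk}. Hence
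\[
\EE[G^\mu J^\mu](t,x)\le CT^d.
\]
It follows that
\[
Y^\mu\coloneqq\int_0^T\av{\min\{1,T^{-d-2}G^\mu J^\mu\}}\dL t
\]
has expectation at most $C/T$. Changing $\omega_k$ changes the integrand at $x$ by at most $\min\{1,e^{CT-\dist(x,k)}\}$, so $Y^\mu$ is admissible. Thus $Y^\mu\le C/T$ for all $\mu\in\cN$. Now choose $\mu$ as in \eqref{eq:shadow}. The second claim of the proposition follows from
\[
G^3\one_{\{J>T^{d+2}\}}\le\min\{1,T^{-d-2}GJ\}.
\]

\emph{Step 2: Both phases are present.} We claim that there is $c_*>0$ such that, for $t\le T$,
\begin{equation}\label{eq:phases}
\av{G^2}\le c_*\quad\Longrightarrow\quad\av{\one_{\{z\ge1\}}}\ge c_*\ \text{ and }\ \av{\one_{\{z\le-1\}}}\ge c_*.
\end{equation}
In the constrained case, the mass is conserved and $z_0$ is bounded, so $\av{\frac23-\phi(u)}\ge c$. The function $\frac23-\phi(u)$ is at most $CG^2$ where $z>-1$, and at most $\frac43$ elsewhere. This proves the claim for $\{z\le-1\}$, and the other set is treated in the same way.

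For the unconstrained case put $X\coloneqq\max\{-1,\min\{z,1\}\}$. At each integer time, $\av X$ is admissible and has expectation zero by symmetry, so $|\av X|\le1/T$. By \eqref{eq:unit}, $X(t,x)=X(\lfloor t\rfloor,x)\in\{\pm1\}$ unless $|z(t,x)|\le C$. The exceptional points have volume fraction at most $C\av{G^2}$. This proves \eqref{eq:phases}.

\emph{Step 3: The bound on $\av{G^3}$.} Define $X^\m=\max\{-1,\min\{z^\mu,1\}\}$ for $\mu\in\cN$, and fix an integer $t\le T$. Let $\bar X^\mu(x)$ be the average of $X^\mu(t,\cdot)$ over $x+[0,R)^d$, where $R\le L/2$ is a multiple of $p$. The law of $z^\mu$ is invariant under $p\Z^d$, so $m^\mu\coloneqq\EE\bar X^\mu(x)$ does not depend on $x$.

By Lemma~\ref{lem:speed}, $X^\mu(t,y)$ is within $e^{-T}$ of a function of the variables $\omega_k$ with $\dist(k,y)\le CT$. Therefore
\[
\operatorname{Var}\bar X^\mu(x)\le C(T/R)^d+Ce^{-T}.
\]
Choose $R\le CT$ so that $\EE\av{|\bar X^\mu-m^\mu|}\le c_*/2$. The variable $\av{|\bar X^\mu-m^\mu|}$ is admissible. With $\mu$ as in \eqref{eq:shadow}, the true solution therefore satisfies $\av{|\bar X-m^\mu|}\le c_*$.

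If $\av{G^2}\le c_*$, then $\av{|X-m^\mu|}\ge2c_*$ by \eqref{eq:phases}. Since $|\nabla X|\le\one_{\{|z|\le1\}}\le CG^3$, we conclude that
\[
c_*\le\av{|X-\bar X|}\le CR\av{|\nabla X|}\le CT\av{G^3}.
\]
If $\av{G^2}>c_*$, then $\av{G^3}\ge c_*^{3/2}$. By \eqref{eq:unit}, $G$ changes by a bounded factor in unit time, so the bound extends to all $t\le T$.
\end{proof}

\section{Growth of domains: Proof of Theorem~\ref{thm:domains}}

A flat interface provides a long path within the positive phase. Symmetry and positive correlations then provide such paths in many directions at once, and these leave no room for a flat interface near their common starting point.

Fix $t\le T$. Let $\zeta$ be the convolution of $z(t,\cdot)$ with a smooth probability density supported in $B_1$, so that $|\zeta-z|\le1$. Put $q\coloneqq G^2(|\nabla^2z|^2+\sigma^2)$.

\begin{lemma}\label{lem:flat}
For $s\in\R$ there is $\delta=\delta(d,s)>0$ with the following property. Suppose that $R\ge1$ and
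\begin{equation}\label{eq:flat}
\gamma(R)\int_{B_{10R}(k)}q\dL x\le\delta.
\end{equation}
If $x_0\in\overline{B_R(k)}$ and $\zeta(x_0)=s$, then $\{\zeta=s\}$ contains a graph through $x_0$, of slope at most $\frac1{8d}$, over a $(d-1)$-dimensional disc with center $x_0$ and radius $3R$.
\end{lemma}

\begin{proof}
Denote the integral in \eqref{eq:flat} by $Q$, and allow the constants to depend on $s$. If $\zeta(x)=s$, then $G\ge c$ on $B_1(x)$. By $1-|\nabla z|\le\sigma$ and Poincar\'e's inequality,
\begin{equation}\label{eq:point}
|\nabla^2\zeta(x)|^2+(1-|\nabla\zeta(x)|)^2\le C\int_{B_1(x)}q.
\end{equation}
In particular $|\nabla\zeta|\ge\frac12$ on $\{\zeta=s\}\cap B_{9R}(k)$ if $\delta$ is small.

In the tangent plane at $x_0$, take the largest open disc $\Pi$ with center $x_0$ and radius at most $3R$ over which the level set contains a graph through $x_0$ of slope at most $1$. Let $v\colon\Pi\to\R^d$ be the restriction of $\nabla\zeta$ to this graph. The graph has bounded area in each unit ball, so \eqref{eq:point} yields both $|\nabla v|^2\le CQ$ and $\int_\Pi|\nabla v|^2\le CQ$. The potential estimate on convex sets \cite[Lemma 7.16]{GT} gives
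\[
\operatorname*{osc}_\Pi v\le C\sup_{y\in\Pi}\int_\Pi\frac{|\nabla v(y')|}{|y-y'|^{d-2}}\dL y'\le C\sqrt{\gamma(R)Q}.
\]
In the last step we used the pointwise bound where $|y-y'|\le1$ and the Cauchy--Schwarz inequality elsewhere. So the slope is at most $\frac1{8d}$ for small $\delta$. If the radius of $\Pi$ were less than $3R$, the implicit function theorem would extend the graph to a larger disc.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
We treat the positive phase; for the other one, replace $z$ by $-z$. Choose $\mu\in\cN$ as in \eqref{eq:shadow} and let $j=\lfloor t\rfloor$. By \eqref{eq:unit} there is a constant $C_0$ with $|\zeta-z^\mu(j,\cdot)|\le C_0$. Set
\[
s_0\coloneqq2C_0+5,\qquad R\coloneqq\big\lceil4d(r+p\sqrt d)\big\rceil\le CT.
\]
Call a site $k$ \emph{flat} if \eqref{eq:flat} holds for both $s=2$ and $s=s_0$. Since $\av q\le\ell^{-2}$, the fraction of sites that are not flat is at most $C\gamma(r)r^d\ell^{-2}$. By choosing the constant $c$ in the theorem small, we can make this fraction as small as we like. By Lemma~\ref{lem:ell}, the same is true of $\av{G^2}$.

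\emph{Step 1: One path.} For each fixed $M$, the set $\{|z|\le M\}$ has volume fraction at most $C(M)\av{G^2}$. By \eqref{eq:phases} and $|\nabla z|\le1$, a fraction $c_1>0$ of the sites $k$ are therefore flat and satisfy $\zeta(k)\ge s_0$. Each of them is joined to $\p B_R(k)$ by a path in $\{\zeta\ge s_0\}$. Indeed, follow a ray from $k$, and if it meets $\{\zeta=s_0\}$, continue within the graph provided by Lemma~\ref{lem:flat}. This is where $d\ge2$ is needed.

\emph{Step 2: Paths in many directions.} Cover the unit sphere by a fixed finite family of caps $U$ of diameter at most $\frac1{4d}$. For any cap $U$, let $h_U(k)$ be the supremum of $\min z^\mu(j,\cdot)$ over the paths in $\overline{B_R(k)}$ from $k$ to $k+RU$. With $U$ ranging over the family and $g$ over the symmetries of the cube, put
\[
h(k)\coloneqq\max_Uh_U(k),\qquad h^*(k)\coloneqq\max_U\min_gh_{gU}(k).
\]
Regard $\mu,j,R$ as deterministic for the moment. By \eqref{eq:Jk}, $h_U(k)$ is nondecreasing in each of the variables $\omega_{k'}$. The law of $h_{gU}(k)$ depends neither on $k$ nor on $g$. Harris' inequality~\cite{Harris} states that increasing events in independent variables are positively correlated. Hence, for every $s$,
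\begin{equation}\label{eq:Harris}
\PP(h^*(0)\ge s)\ge\big(c\,\PP(h(0)\ge s)\big)^{2^dd!}.
\end{equation}
By Lemma~\ref{lem:speed} and $R\le CT$, the averages over all sites of
\[
\min\{1,(h(k)-C_0-4)_+\}\qquad\text{and}\qquad\min\{1,(h^*(k)-C_0-3)_+\}
\]
are admissible. So \eqref{eq:conc} holds for them, simultaneously for all $\mu,j,R$.

We return to our choice of $\mu,j,R$. By Step 1 the first average is at least $c_1$, and so $\PP(h(0)\ge C_0+4)\ge c_1/2$. By \eqref{eq:Harris} and \eqref{eq:conc}, the second average is at least some $c_2>0$. Thus a fraction $c_2/2$ of the sites are flat and satisfy $h^*(k)>C_0+3$. For each such site there is a cap $U$ such that $k$ is joined to every $k+R\,gU$ by a path in $\overline{B_R(k)}\cap\{\zeta>2\}$.

\emph{Step 3: A ball in the positive phase.} We claim that $\zeta>2$ on $B_{R/(4d)}(k)$ for each such $k$. Otherwise this ball contains a point $x_0$ with $\zeta(x_0)=2$. Consider the graph through $x_0$ from Lemma~\ref{lem:flat}, and let $n$ be the normal of its base disc. The graph extends over the whole projection of $\overline{B_R(k)}$, where its height is at most $\frac R{4d}$.

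Take $v\in U$. By matching the largest coordinates and all the signs, we find $g$ with $gv\cdot n\ge\frac1d$. The endpoints $y_\pm$ of the paths belonging to $\pm g$ then satisfy $\pm(y_\pm-x_0)\cdot n\ge\frac R{2d}$. So they lie on opposite sides of the graph. This is impossible, because they are connected in $\overline{B_R(k)}\cap\{\zeta>2\}$.

It follows that $u>\tanh1>\frac12$ on $B_r(x)$ for every $x\in k+[0,p)^d$.
\end{proof}

It only remains to prove Lemma~\ref{lem:ell}.

\begin{proof}[Proof of Lemma~\ref{lem:ell}]
The bound on $\lambda$ is contained in \eqref{eq:Hell}. Let $Q$ be a cube of side $\tau\ge1$, and let $n$ be the mean of $\nabla z$ over $Q$. We have $1=\sigma+\nabla z\cdot(\nabla z-n)+n\cdot\nabla z$ and $G^2\nabla z=\nabla\phi(u)$. Young's inequality and the divergence theorem give
\[
\int_QG^2\le\frac12\int_QG^2+\int_QG^2\big(\sigma^2+|\nabla z-n|^2\big)+C\tau^{d-1}.
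\]
Since $|\nabla\log G|\le2$, we have $\sup_QG\le e^{C\tau}\inf_QG$. Poincar\'e's inequality therefore implies $\int_QG^2|\nabla z-n|^2\le e^{C\tau}\int_QG^2|\nabla^2z|^2$. Averaging over all translates of $Q$, we obtain
\[
\av{G^2}\le\frac C\tau+e^{C\tau}\ell^{-2}\av{G^2}.
\]
For large $\ell$ the choice $\tau=c\log\ell$ gives $E\le C/\log\ell$. For bounded $\ell$ this is trivial.

Next, $\av{|\nabla\phi(u)|}\ge\av{G^2(1-\sigma)}\ge(1-\ell^{-1})\av{G^2}\ge\frac12\av{G^2}$. The second fundamental form of the level sets satisfies $|A||\nabla z|\le|\nabla^2z|$, whence $\av{|A||\nabla\phi(u)|}\le\ell^{-1}\av{G^2}$. This proves the bound on the mean of $|A|$. Finally, almost every level set is smooth. A component $\Gamma$ of diameter at most $r<L/2$ lifts to a closed hypersurface in $\R^d$. With its unit normal $\nu$ and any $x_0\in\Gamma$,
\[
(d-1)\mathcal H^{d-1}(\Gamma)=\int_\Gamma H\,(x-x_0)\cdot\nu\le r\sqrt{d-1}\int_\Gamma|A|.
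\]
The last assertion now follows from the coarea formula.
\end{proof}

\end{document}
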